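\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{para}[theorem]{}

\newcommand{\MS}{\mathbf{MS}}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\Shv}{\mathbf{Shv}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\gys}{\mathrm{gys}}
\newcommand{\Ex}{\mathrm{Ex}}
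\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{The six operations without homotopy invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the non-$\Aff^1$-invariant motivic spectra of Annala, Hoyois and Iwasa satisfy base change and the projection formula for every proper morphism of quasi-compact quasi-separated derived schemes. They therefore carry Grothendieck's six operations, with Poincar\'e duality for smooth morphisms, although the localization theorem is false for them. We deduce Atiyah duality for smooth proper morphisms, and a Riemann-Roch formula that requires neither projectivity nor homotopy invariance.

The proofs rest on an explicit formula for the inverse image of a motivic spectrum.
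\end{abstract}

\section*{Introduction}

Let $f\colon X\to S$ be a proper morphism, and consider a cartesian square
\begin{equation}\label{square}
\vcenter{\xymatrix{X'\ar[r]^{g'}\ar[d]_{f'}&X\ar[d]^{f}\\ S'\ar[r]^{g}&S.}}
\end{equation}
In the stable homotopy category $\SH$ of Morel and Voevodsky, the direct image $f_*$ satisfies base change and the projection formula:
\begin{equation}\label{formulas}
g^*f_*A\simeq f'_*g'^*A,\qquad f_*A\otimes M\simeq f_*(A\otimes f^*M).
\end{equation}
This was announced by Voevodsky, proved by Ayoub for projective morphisms (\cite{Ay}), and extended to proper ones by Cisinski and D\'eglise (\cite{CD}). The formulas lead to the exceptional functors $f_!$, $f^!$ and to a duality theorem for smooth morphisms. Following an idea of D\'eglise, A.~Navarro and J.~Navarro (\cite{NN}) derived from this duality the Riemann-Roch formula for proper morphisms between smooth schemes, a case of Grothendieck's problem \cite[XIV.2]{SGA6}.

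All these results are confined to $\Aff^1$-invariant theories. This leaves out the algebraic $K$-theory of singular schemes, topological cyclic homology, and Hodge, crystalline and prismatic cohomology. To include them, Annala, Hoyois and Iwasa introduced a larger category $\MS_S$ of motivic spectra, in which excision for smooth blow-ups replaces homotopy invariance (\cite{AI}, \cite{AHI1}). Using Tang's Gysin maps (\cite{Ta}), they proved that $f_\sharp\Sigma^{-\Omega_f}\simeq f_*$ when $f$ is smooth and projective. They describe this theorem as
\begin{quotation}
``hopefully a first major step towards a six-functor formalism for some theory of non-$\Aff^1$-invariant motivic spectra'' (\cite[\S1]{AHI2}),
\end{quotation}
and they leave the smooth proper case open (\cite[Remark 1.3]{AHI2}). Park has proved the analogue of their theorem in logarithmic motivic homotopy theory, also for projective morphisms (\cite{Pa}), and Kipp has constructed six operations for syntomic cohomology (\cite{Ki}). To our knowledge, the formulas (\ref{formulas}) were not known in $\MS$ even for the embedding of a point in a line.

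The obstacle is the localization theorem of Morel and Voevodsky. It is the starting point of \cite{Ay}, \cite{CD} and of later criteria such as \cite{Ma}, and it is false in $\MS$ (cf.\ \cite[Remark 2.5]{AHI2}).

We show that the six operations nevertheless exist, and that they exist on $\MS$ itself. All schemes are quasi-compact quasi-separated derived schemes, and fibre products are derived.

\medskip
\noindent\textbf{Theorems \ref{main} and \ref{six}.} {\it The formulas (\ref{formulas}) hold in $\MS$ for every proper morphism $f$ and every morphism $g$. If $g$ is smooth, then also $g_\sharp f'_*\simeq f_*g'_\sharp$.

The categories $\MS_S$ form a six-functor formalism in which $f_!$ and $f^!$ are defined for all separated morphisms of finite type, and
$$
f_!\simeq f_*\ \text{ for $f$ proper},\qquad f^!\simeq\Sigma^{\Omega_f}f^*\ \text{ for $f$ smooth}.
$$}

In particular, every smooth proper scheme is dualizable in $\MS_S$ (Corollary \ref{atiyah}). The category of a closed subscheme is a category of modules over the ambient scheme (Corollary \ref{modules}), which is what remains of localization. Every motivic spectrum satisfies excision for derived blow-ups (Corollary \ref{blowup}). Finally, the Riemann-Roch theorem of \cite{NN} extends to all oriented theories in $\MS$ (Corollary \ref{RR}).

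Our proof avoids localization by computing inverse images. A motivic spectrum $A$ is a sequence of Nisnevich sheaves $A_n$. Its inverse image is obtained by pulling back these sheaves and then imposing $\PP^1$-stability and blow-up excision, and the second condition is hard to control. We prove that it is automatic (Theorem \ref{formula}):
$$
(g^*A)_0\simeq\colim_n\,\Omega^n_{\PP^1}\,g^{-1}A_n .
$$
The right side commutes with direct images along closed immersions, because $g^{-1}$ does. The main step (Proposition \ref{line}) applies this fact to the diagonal of $\PP^1$, and concludes that the right side commutes with direct image along $\PP^1$ too. The argument is in the spirit of Atiyah's rotation trick for Bott periodicity. To reach all proper morphisms we use Chow's lemma, as in \cite{CD}, with spectra supported on closed subsets in place of spectra on closed subschemes.

Section 1 fixes the notation and states the results we borrow. Section 2 deals with closed immersions at the level of sheaves, and Section 3 with proper morphisms. The main theorems are proved in Section 4, and the last section contains the applications.

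\section{Preliminaries}

From now on, \emph{scheme} means quasi-compact quasi-separated derived scheme, and \emph{category} means $\infty$-category. A morphism is of finite type, separated, proper or a closed immersion if its classical truncation is. Open subschemes are quasi-compact unless we say otherwise.

\begin{para}[Sheaves]
Let $\Shv_S$ be the category of Nisnevich sheaves of spectra on the category $\Sm_S$ of smooth $S$-schemes. For a presheaf of spaces $H$, we write $H_+\in\Shv_S$ for the sheafification of $\Sigma^\infty_+H$. The objects $Y_+$, with $Y\in\Sm_S$, are compact generators.

A morphism $f$ induces adjoint functors $(f^{-1},f_*)$. Both preserve colimits, since $f^{-1}$ preserves compact objects. If $f$ is smooth, then $f^{-1}$ has a left adjoint $f_\natural$, which commutes with inverse images and satisfies the projection formula.

Let $\iota\colon T\to\PP^1_+$ be the fibre of $\PP^1_+\to\one$. Any section of $\PP^1$ gives a splitting $\PP^1_+=\one\oplus T$, so $T$ is the pointed projective line.
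\end{para}

\begin{para}[Lax spectra]
Let $\D_S$ be the category of lax $T$-spectra in $\Shv_S$ (\cite[\S1.3]{AI}). Its objects are symmetric sequences $E=(E_m)$ with compatible maps $T\otimes E_m\to E_{m+1}$; precisely, they are the modules over the free commutative algebra on $T$ placed in level one. It is a stable, compactly generated, symmetric monoidal category, and its compact objects are closed under $\otimes$. The functors $f^{-1}$, $f_*$, $f_\natural$ act on it levelwise.

We write $E^M$ for the internal Hom from $M$ to $E$, pulling $M$ back from the base when needed. We regard sheaves as lax spectra through the left adjoint of $E\mapsto E_0$; if $M$ is a sheaf, $E^M$ is computed levelwise. Write $E^{\PP^1}$ for $E^{\PP^1_+}$, and let
$$r\colon E^{\PP^1}\to E^T$$
be induced by $\iota$.

Let $\sh$ be the shift, $(\sh E)_m=E_{m+1}$, and put $RE=(\sh E)^T$. The structure maps of $E$ define a map $\lambda_E\colon E\to RE$. We have $RE=E^F$, where $F$ is the free lax spectrum on $T$ in level one, and $\lambda_E$ is induced by the canonical map $F\to\one$. The object $F$ is compact.
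\end{para}

\begin{para}[Motivic spectra]\label{MS}
Let $M_n\in\Shv_S$ be the total cofibre of the blow-up square of the origin in $\PP^n_S$. By Zariski descent it is also the total cofibre of the corresponding square for $\Aff^n_S$. The category $\MS_S$ of \cite{AHI2} is the full subcategory of those $E\in\D_S$ such that
$$
\lambda_E\text{ is invertible}\qquad\text{and}\qquad E^{M_n}=0\ \text{ for all }n\geq1 .
$$
Its objects satisfy excision for all blow-ups of smooth $S$-schemes in smooth centres (\cite[Proposition 2.2]{AHI1}). The inclusion has a symmetric monoidal left adjoint $L$.

These subcategories are stable under colimits, $\sh$, direct images and smooth inverse images. The operations on $\MS$ are $f_*$, $f^*=Lf^{-1}$ and, for smooth $f$, $f_\sharp=Lf_\natural$. When $f$ is smooth we also write $f^*$ for $f^{-1}$. For a locally free sheaf $N$, let $\Sigma^N$ be the autoequivalence given by tensoring with its Thom space.

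An object of $\D_X$ is \emph{supported} on a closed subset $Z$ if it vanishes on every open subscheme disjoint from $Z$. If $E$ is supported on $Z$ and $j\colon V\to X$ is an open subscheme containing $Z$, then $E\simeq j_*j^*E$ by Zariski descent.
\end{para}

\begin{definition}
For $E\in\D_S$, put $QE=\colim_n E^{F^{\otimes n}}$, the $n$-th transition map being $(\lambda_E)^{F^{\otimes n}}$. A map $\alpha$ is a \emph{$Q$-equivalence} if $Q\alpha$ is invertible.
\end{definition}

The next lemma adapts the theory of semistable symmetric spectra (\cite[\S5.6]{HSS}).

\begin{lemma}\label{Q}
\begin{enumerate}
\item[(a)] The functor $Q$ commutes with colimits, direct images and smooth inverse images. For compact $M$ we have $Q(E^M)\simeq(QE)^M$, naturally in $M$.
\item[(b)] The functor $L$ inverts $Q$-equivalences.
\item[(c)] If $\lambda_E$ is a $Q$-equivalence, then so is $E\to QE$, and $\lambda_{QE}$ is invertible.
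\item[(d)] Let $\alpha\colon E\to E'$ be a map. If there exists $\rho\colon E'\to RE$ with $\rho\circ\alpha\simeq\lambda_E$ and $R\alpha\circ\rho\simeq\lambda_{E'}$, then $\alpha$ is a $Q$-equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The listed functors, and $(-)^M$ for compact $M$, preserve colimits and commute with $(-)^{F^{\otimes n}}$.

(b) Suppose that $QE=0$ and let $A\in\MS_S$. Any composite $E\to A\to QA$ factors through $QE$, and $A\to QA$ is invertible. So every map $E\to A$ is null, and $LE=0$. Apply this to the cofibre of a $Q$-equivalence.

(c) By (a), all the transition maps defining $QE$ are $Q$-equivalences, hence so is $E\to QE$. Naturality in (a), applied to $F\to\one$, identifies $\lambda_{QE}$ with $Q\lambda_E$.

(d) For compact $M$ we have $[M,QE]=\colim_n[M\otimes F^{\otimes n},E]$. The maps
$$[M\otimes F^{\otimes n},E']\to[M\otimes F^{\otimes n+1},E]$$
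induced by $\rho$ give an inverse to $\alpha$ in the colimit.
\end{proof}

\begin{para}[Gysin maps]\label{gysin}
Let $p\colon V\to S$ be smooth and separated, and let $s$ be a section with conormal sheaf $N$. Tang's Gysin map gives an $\MS_S$-linear transformation of functors $\MS_V\to\MS_S$,
$$\gys_s\colon p_\sharp\to\Sigma^Ns^*$$
(\cite{Ta}, \cite[Construction 2.6]{AHI2}). We use four facts about it.
\begin{enumerate}
\item[(G1)] It is compatible with base change in $S$ (\cite[Proposition 2.9]{AHI2}).
\item[(G2)] Let $u\colon V'\to V$ be \'etale, with $V'$ separated over $S$, and suppose that the preimage of $s$ is a section $s'$. Then $\gys_{s'}u^*$ is the composite $p_\sharp u_\sharp u^*\to p_\sharp\to\Sigma^Ns^*$.

Indeed, $\gys_s$ is the linear extension of the Gysin maps of the pairs $(Y,Y_s)$, $Y\in\Sm_V$. These are functorial, so we may apply them to the morphisms of pairs $(Y\times_VV',Y_s)\to(Y,Y_s)$ (\cite[Theorem 2.3(i)]{AHI2}).
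\item[(G3)] For the zero section of $\PP^1_S$, the sequence $\one\xrightarrow{\infty}\PP^1_+\xrightarrow{\gys}\Sigma^N\one$ is a cofibre sequence (\cite[Theorem 2.3(iii)]{AHI2}).
\item[(G4)] Let $p_1,p_2$ be the projections of $V\times_SV$, and regard the diagonal $\delta$ as a section of $p_1$. Consider
$$\tau_p\colon p^*p_\sharp\simeq p_{1\sharp}p_2^*\xrightarrow{\gys_\delta}\Sigma^{\Omega_p}.$$
For $V=\PP^n_S$, its adjoint $\nu_p\colon p_\sharp\to p_*\Sigma^{\Omega_p}$ is invertible (\cite[Theorem 1.1(i), Construction 5.3]{AHI2}).
\end{enumerate}
\end{para}

\section{Direct image for closed immersions}

\begin{para}[Exchange maps]\label{Phi}
Fix a morphism $g\colon S'\to S$. For an $S$-scheme $P$, let $g_P\colon P'\to P$ be its base change. The letter $\Phi$ denotes either of the following families of functors:
\begin{enumerate}
\item[(I)] $\Phi=g_P^{-1}\colon\D_P\to\D_{P'}$, with $g$ arbitrary;
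\item[(II)] $\Phi=g_{P\natural}\colon\D_{P'}\to\D_P$, with $g$ \'etale.
\end{enumerate}
We treat both cases at once. An \emph{object over $P$} is an object of the source of $\Phi$. Morphisms of $S$-schemes, open subschemes and closed subsets are tacitly base changed to $S'$ where necessary.

The functors $\Phi$ preserve colimits, are $\D_S$-linear, and commute with $\sh$ and with inverse images. By adjunction we get maps
$$
e_f(E)\colon\Phi f_*E\to f_*\Phi E,\qquad\varepsilon_M(E)\colon\Phi(E^M)\to(\Phi E)^M,
$$
for $f$ a morphism of $S$-schemes and $M\in\D_S$. They have the usual properties of mates:
\begin{enumerate}
\item[(E1)] $e_{fh}(E)=f_*e_h(E)\circ e_f(h_*E)$, and $e_\id=\id$.
\item[(E2)] The formation of $e_f$ commutes with smooth base change on the target of $f$.
\item[(E3)] The map $\varepsilon_M$ is natural and exact in $M$. If $Y\in\Sm_S$ and $c\colon Y\times_SP\to P$ is the projection, then $\varepsilon_{Y_+}(E)=e_c(c^*E)$.
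\item[(E4)] $\lambda_{\Phi E}=\varepsilon_T(\sh E)\circ\Phi\lambda_E$.
\end{enumerate}
By (E3) and (E4), for any map $w\colon E\to(\sh E)^{\PP^1}$ we have
\begin{equation}\label{lambda}
r\circ w\simeq\lambda_E\quad\Longrightarrow\quad r\circ\varepsilon_{\PP^1_+}\circ\Phi w\simeq\lambda_{\Phi E}.
\end{equation}
\end{para}

The following lemma, and the second case of the proposition after it, use those parts of the proof of the localization theorem that do not involve $\Aff^1$ (\cite[\S3.2]{MV}, \cite{Kh}).

\begin{lemma}\label{weil}
Let $i\colon Z\to S$ be a closed immersion and $Y\in\Sm_Z$. Let $i_*Y$ be the sheaf of spaces $X\mapsto Y(X_Z)$ on $\Sm_S$, and let $U$ be the sheaf represented by the open complement of $Z$, which need not be quasi-compact. Then
$$i_*(Y_+)\simeq\cofib\bigl(U_+\to(i_*Y)_+\bigr).$$
\end{lemma}

\begin{proof}
Work with presheaves of spectra that vanish on the empty scheme. If $H$ is a presheaf of spaces on $\Sm_Z$ with $H(\emptyset)$ contractible, let $H^+$ agree with $\Sigma^\infty_+H$ on nonempty schemes and vanish on $\emptyset$. The direct image of presheaves preserves colimits, and objectwise
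$$i_*(H^+)=\cofib(\Sigma^\infty_+U\to\Sigma^\infty_+i_*H).$$
It is enough to show that this direct image preserves Nisnevich-local equivalences, for we can then apply it to $Y^+\to Y_+$.

These equivalences are generated by the maps $J^+\to W^+$, where $W\in\Sm_Z$ and $J\subset W$ is a covering sieve containing the empty scheme. So we must show that $i_*J\to i_*W$ is a local equivalence. Its pullback along a map $X\to i_*W$ is the sieve of those $X_1\to X$ for which $X_{1,Z}\to W$ belongs to $J$. After a Zariski refinement, the members of a Nisnevich covering of $X_Z$ lift to \'etale $X$-schemes. Together with the open subschemes of $X$ disjoint from $X_Z$, these lifts form a Nisnevich covering of $X$. Hence the sieve is covering.
\end{proof}

\begin{proposition}\label{closed}
If $i\colon Z\to P$ is a closed immersion of $S$-schemes, then $e_i$ is invertible.
\end{proposition}

\begin{proof}
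We may assume that $P=S$. All the functors act levelwise and preserve colimits, so it suffices to evaluate $e_i$ on generators $Y_+$ and to use Lemma \ref{weil}. Primes denote base change to $S'$.

\emph{Case (I).} By (E2) and Zariski descent we may assume that $S=\Spec K$, $Z=\Spec\bar K$, $S'$ and $Y$ are affine. Clearly $g^{-1}U=U'$. We must prove that $g^{-1}i_*Y\to i'_*Y'$ is an isomorphism of sheaves of spaces.

Both $i_*Y$ and $i'_*Y'$ are restrictions of the functor
$$H(\Lambda)=Y(\Lambda\otimes_K\bar K)$$
on derived $K$-algebras. So it suffices to show that $H$ is left Kan extended from smooth $K$-algebras. By Mathew's criterion (\cite[Proposition A.0.1]{EHKSY}), this holds for any functor that
\begin{enumerate}
\item preserves filtered colimits;
\item sends henselian surjections to maps that are surjective on $\pi_0$;
\item preserves fibre products of two henselian surjections.
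\end{enumerate}
The functor $-\otimes_K\bar K$ preserves filtered colimits and fibre products of surjections. It preserves henselian surjections, since a quotient of a henselian pair is henselian. The functor of points of the smooth affine scheme $Y$ has all three properties, the second being the lifting theorem for smooth algebras along henselian pairs (cf.\ the proof of \cite[Proposition A.0.4]{EHKSY}). Thus $H$ has them too.

\emph{Case (II).} Now $Y\in\Sm_{Z'}$, and we may also regard it as a smooth $Z$-scheme. We claim that
$$
\xymatrix{U'\ar[r]\ar[d]&g_\natural i'_*Y\ar[d]\\ U\ar[r]&i_*Y}
$$
is a pushout of sheaves of spaces on $\Sm_S$. This can be checked after pullback along every map $X\to i_*Y$ with $X\in\Sm_S$. Such a map determines a section $t$ of the \'etale morphism $X'_Z\to X_Z$, and $t$ is an open immersion.

The pullback of $g_\natural i'_*Y$ is the subsheaf of $X'$ of those maps that agree with $t$ over $Z$. It is represented by the open subset
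$$V=X'\setminus\bigl(X'_Z\setminus t(X_Z)\bigr),$$
which need not be quasi-compact. The pullbacks of $U$ and $U'$ are $X_U$ and $V_U$. Since $V\to X$ is \'etale and is an isomorphism over $X_Z$, we obtain a Nisnevich square, which is a pushout.
\end{proof}

\section{Direct image for proper morphisms}

The map $e_f$ need not be invertible for a proper morphism $f$. We show here that it is a $Q$-equivalence on motivic spectra.

\begin{definition}
For a morphism $f\colon X\to P$ of $S$-schemes, let $\G(f)$ be the class of motivic spectra $B$ over $X$ such that $e_f(B)$ is a $Q$-equivalence. We call $f$ \emph{good} if every motivic spectrum over $X$ belongs to $\G(f)$.
\end{definition}

\begin{lemma}\label{formal}
\begin{enumerate}
\item[(a)] The class $\G(f)$ is a thick subcategory, and membership in it is Zariski local on $P$.
\item[(b)] If $B\in\G(h)$, then $B\in\G(fh)$ if and only if $h_*B\in\G(f)$. In particular, composites of good morphisms are good.
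\item[(c)] Closed immersions are good.
\item[(d)] Let $B$ be supported on a closed subset contained in an open subscheme $j\colon V\to X$. Then $B\in\G(f)$ if and only if $j^*B\in\G(fj)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from (E1), (E2) and Lemma \ref{Q}(a). Part (c) is Proposition \ref{closed}. In (d), the objects $B$ and $\Phi B$ are supported on the given subset, so both are direct images of their restrictions to $V$. Hence $e_j(j^*B)$ is invertible, and (b) applies.
\end{proof}

\begin{lemma}\label{gamma}
Let $s$ be a section of $p\colon\PP^1_X\to X$, and let $C\in\MS_X$. There is a map $\gamma\colon s_*(C^T)\to p^*C$ such that the composite
$$C^T\xrightarrow{p_*\gamma}C^{\PP^1}\xrightarrow{r}C^T$$
is the identity.
\end{lemma}

\begin{proof}
Passing to right adjoints in $\gys_s$ gives $\gamma_0\colon s_*\Sigma^{-N}C\to p^*C$. By linearity, $p_*\gamma_0\colon\Sigma^{-N}C\to C^{\PP^1}$ is obtained by mapping $\gys\colon\PP^1_+\to\Sigma^N\one$ into $C$. So $r\circ p_*\gamma_0$ is induced by $\gys\circ\iota\colon T\to\Sigma^N\one$.

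This last map is invertible. Indeed, the question is local on $X$, so we may move $s$ to the zero section by an automorphism of $\PP^1_X$. Then (G3) applies, since $T$ is complementary to the section $\infty$. Now take $\gamma=\gamma_0\circ s_*(r\circ p_*\gamma_0)^{-1}$.
\end{proof}

\begin{proposition}\label{line}
For every $S$-scheme $P$, the projection $\pi\colon\PP^1_P\to P$ is good.
\end{proposition}

\begin{proof}
Put $X=\PP^1_P$. Let $p,q\colon X\times_PX\to X$ be the projections, $\delta$ the diagonal, and $\Pi=\pi p=\pi q$. Let $B$ be a motivic spectrum over $X$, and put $C=\sh B$. Lemma \ref{gamma}, applied to the section $\delta$ of $p$, gives a map
$$
\gamma\colon\delta_*B\to p^*C\qquad\text{with}\qquad r\circ p_*\gamma\simeq\lambda_B .
$$
Push it forward along the other projection. By smooth base change we get
$$u=q_*\gamma\colon B\to q_*p^*C=\pi^*\pi_*C .$$
Under the identifications $(\pi_*C)^{\PP^1}=\Pi_*p^*C=\pi_*(C^{\PP^1})$ we have $\pi_*u=\Pi_*\gamma=\pi_*p_*\gamma$. Hence $r\circ\pi_*u\simeq\lambda_{\pi_*B}$.

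Define $\rho$ as the composite
$$
\pi_*\Phi B\xrightarrow{\pi_*\Phi u}\pi_*\Phi\pi^*\pi_*C=(\Phi\pi_*C)^{\PP^1}\xrightarrow{r}(\Phi\pi_*C)^T=R\Phi\pi_*B .
$$
By Lemma \ref{Q}(d), it suffices to check that both triangles in the following diagram commute up to homotopy:
$$
\xymatrix@C=50pt{\Phi\pi_*B\ar[r]^{e_\pi}\ar[d]_\lambda&\pi_*\Phi B\ar[d]^\lambda\ar[dl]_\rho\\ R\Phi\pi_*B\ar[r]_{Re_\pi}&R\pi_*\Phi B.}
$$

For the upper triangle, the naturality of $e_\pi$, (E3) and (\ref{lambda}) give
$$
\rho\circ e_\pi(B)\simeq r\circ\varepsilon_{\PP^1_+}\circ\Phi(\pi_*u)\simeq\lambda_{\Phi\pi_*B}.
$$

For the lower one, (E2) gives $\pi^*e_\pi(C)=e_q(p^*C)$. By the naturality of $e_q$,
$$
Re_\pi\circ\rho\simeq r\circ\pi_*\bigl(e_q(p^*C)\circ\Phi q_*\gamma\bigr)\simeq r\circ\Pi_*\Phi\gamma\circ\pi_*e_q(\delta_*B).
$$
Since $q\delta=\id=p\delta$, property (E1) shows that the two maps
$$\pi_*e_q(\delta_*B),\ \pi_*e_p(\delta_*B)\colon\ \pi_*\Phi B\to\Pi_*\Phi\delta_*B$$
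are both right inverse to $\Pi_*e_\delta(B)$. The map $e_\delta$ is invertible by Proposition \ref{closed}, so they are homotopic. We may therefore replace $q$ by $p$ in the last expression. Using the naturality of $e_p$, (E3) and (\ref{lambda}), we find
$$
Re_\pi\circ\rho\simeq\pi_*\bigl(r\circ\varepsilon_{\PP^1_+}\circ\Phi(p_*\gamma)\bigr)\simeq\pi_*\lambda_{\Phi B}=\lambda_{\pi_*\Phi B}.\qedhere
$$
\end{proof}

\begin{lemma}\label{supports}
Let $f\colon X\to P$ be of finite type, and let $Z\to X$ be a closed immersion such that $Z\to P$ is also a closed immersion. Then every motivic spectrum $B$ supported on $Z$ belongs to $\G(f)$.
\end{lemma}

\begin{proof}
We may work near a point $y$ of $P$ and assume that $P$ is affine. If $y\notin f(Z)$, then $B$ vanishes over a neighbourhood of $y$. Otherwise choose an affine open $j\colon V\to X$ containing the point of $Z$ over $y$. The closed set $f(Z\setminus V)$ misses $y$. Replacing $P$ by a principal open subscheme, we may assume that $Z\subset V$.

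Choose a closed immersion $k\colon V\to\Aff^m_P$, and let $l\colon\Aff^m_P\to(\PP^1)^m_P$ be the inclusion. Since $Z$ is proper over $P$, the set $k(Z)$ is closed in $(\PP^1)^m_P$, and $l_*k_*j^*B$ is supported on it. The projection $(\PP^1)^m_P\to P$ is good by Proposition \ref{line}. By Lemma \ref{formal}(d), $k_*j^*B\in\G(\Aff^m_P\to P)$. Parts (b) and (c) of that lemma give $j^*B\in\G(fj)$, and (d) gives $B\in\G(f)$.
\end{proof}

\begin{lemma}\label{space}
For all $n$ and $P$, the projection $\pi\colon\PP^n_P\to P$ is good.
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=1$ being Proposition \ref{line}. Let $b\colon W\to\PP^n_P$ be the blow-up of the origin. Then $W$ is closed in $\PP^{n-1}\times\PP^n_P$, and it is a Zariski $\PP^1$-bundle over $\PP^{n-1}_P$. So $b$ and $\pi b$ are both good, and $b_*b^*B\in\G(\pi)$ for every $B$ by Lemma \ref{formal}(b). The fibre of $B\to b_*b^*B$ is supported on the origin, so it lies in $\G(\pi)$ by Lemma \ref{supports}. Hence $B\in\G(\pi)$.
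\end{proof}

\begin{theorem}\label{good}
Every proper morphism $f\colon X\to P$ of $S$-schemes is good.
\end{theorem}

\begin{proof}
We may assume that $P$ is affine. By \cite[Tags 09ZR, 081F]{St}, there are an affine scheme $P_0$ of finite type over $\mathbb{Z}$, a morphism $P_\cl\to P_0$, a classical proper $P_0$-scheme $X_0$, and a closed immersion of $X_\cl$ into the classical base change of $X_0$ to $P_\cl$. The resulting morphism $h\colon X_\cl\to X_0$ is affine.

We prove, by noetherian induction on a closed subset $Z_0\subset X_0$, that every motivic spectrum $B$ supported on $Z=h^{-1}(Z_0)$ belongs to $\G(f)$. The case $Z_0=X_0$ is the theorem, and the case $Z_0=\emptyset$ is trivial.

Give $Z_0\neq\emptyset$ its reduced structure. Chow's lemma (\cite[Tag 0200]{St}) provides a closed subscheme $W_0\subset\PP^n_{Z_0}$ such that $W_0\to\PP^n_{P_0}$ is a closed immersion and $W_0\to Z_0$ is an isomorphism over a dense open subset. Choose an affine open $U_0\subset X_0$ meeting $Z_0$, so small that over $U_0\cap Z_0$ the scheme $W_0$ is a section lying in a standard affine chart.

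Let $W\subset\PP^n_{X_\cl}$ and $j\colon U\to X$ be the preimages of $W_0$ and $U_0$. Then $W\to\PP^n_P$ is a closed immersion, and the complement $k$ of $W$ in $\PP^n_X$ is quasi-compact. Let $\pi\colon\PP^n_X\to X$ be the projection. Lift the coordinates of the above section to $U_0$, pull them back to $U_\cl$, and lift them to the affine scheme $U$. We obtain a section $s$ of $\pi$ over $U$ with $s(U\cap Z)\subset W$.

Consider the motivic spectra
$$
C=\cofib(k_\sharp k^*\pi^*B\to\pi^*B),\qquad B_1=\pi_*C .
$$
The first is supported on $W$, so $C\in\G(\PP^n_X\to\PP^n_P)$ by Lemma \ref{supports}. Lemmas \ref{space} and \ref{formal}(b) give first $C\in\G(f\pi)$ and then $B_1\in\G(f)$. Moreover, $B_1$ is supported on $Z$.

The natural map $B\to B_1$ has a retraction over $U$. Indeed, $B$ vanishes on the preimage under $s$ of the complement of $W$. By smooth base change, the composite $j^*B\to j^*B_1\to s^*C$ is therefore invertible.

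The fibres of $B\to j_*j^*B$ and $B_1\to j_*j^*B_1$ are supported on $h^{-1}(Z_0\setminus U_0)$, so they lie in $\G(f)$ by induction. Thus $\G(f)$ contains $j_*j^*B_1$, then its retract $j_*j^*B$, and finally $B$.
\end{proof}

\section{The six operations}

\begin{theorem}\label{formula}
Let $\Phi$ be as in \ref{Phi}, and let $A$ be a motivic spectrum. Then $Q\Phi A$ is a motivic spectrum, and $\Phi A\to Q\Phi A$ identifies it with $L\Phi A$. That is,
$$
g^*A\simeq Q\,g^{-1}A\ \text{ for any }g,\qquad g_\sharp A\simeq Q\,g_\natural A\ \text{ for \'etale }g .
$$
\end{theorem}

\begin{proof}
By Theorem \ref{good} and (E3), the map $\varepsilon_{Y_+}$ is a $Q$-equivalence on motivic spectra whenever $Y$ is smooth and proper over $S$. The same then holds for $\varepsilon_M$, for every $M$ in the thick subcategory generated by such $Y_+$. This includes $T$ and all the $M_n$.

Since $\lambda_A$ is invertible, (E4) shows that $\lambda_{\Phi A}$ is a $Q$-equivalence. By Lemma \ref{Q}(c), $\lambda_{Q\Phi A}$ is invertible and $\Phi A\to Q\Phi A$ is a $Q$-equivalence. Furthermore
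$$(Q\Phi A)^{M_n}\simeq Q\bigl((\Phi A)^{M_n}\bigr)\simeq Q\Phi(A^{M_n})=0 .$$
So $Q\Phi A$ is a motivic spectrum, and Lemma \ref{Q}(b) finishes the proof.
\end{proof}

\begin{theorem}\label{main}
Consider a cartesian square (\ref{square}) with $f$ proper. The following canonical transformations of functors on $\MS$ are invertible.
\begin{enumerate}
\item {\bf Base change:} $g^*f_*\to f'_*g'^*$.
\item {\bf Smooth-proper exchange:} $\Ex_g\colon g_\sharp f'_*\to f_*g'_\sharp$, when $g$ is smooth.
\item {\bf Projection formula:} $f_*A\otimes M\to f_*(A\otimes f^*M)$.
\end{enumerate}
\end{theorem}

\begin{proof}
For a motivic spectrum $B$, the exchange map $L\Phi f_*B\to f_*L\Phi B$ is the unique extension of
$$\Phi f_*B\xrightarrow{e_f}f_*\Phi B\to f_*L\Phi B .$$
Theorem \ref{formula} identifies it with the composite
$$Q\Phi f_*B\xrightarrow{Qe_f}Qf_*\Phi B\simeq f_*Q\Phi B,$$
which is invertible by Theorem \ref{good}. This proves 1, and also 2 for \'etale $g$.

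Next, let $g$ be the projection $\PP^n_S\to S$. The square
$$
\xymatrix@C=40pt{g_\sharp f'_*\ar[r]^-{\nu_g}\ar[d]_{\Ex_g}&g_*\Sigma^{\Omega_g}f'_*\ar[d]^\simeq\\ f_*g'_\sharp\ar[r]^-{\nu_{g'}}&f_*g'_*\Sigma^{\Omega_{g'}}}
$$
commutes. Indeed, its two paths are adjoint to $f'^*\tau_gf'_*$ and to $\tau_{g'}f'^*f'_*$, each followed by the counit $f'^*f'_*\to\id$, and these agree by (G1). So $\Ex_g$ is invertible by (G4).

Exchange maps are compatible with composition. Hence 2 holds whenever $S'$ is \'etale over some $\PP^n_S$. A general smooth $S'$ has a finite cover by open subschemes of this kind. By Zariski descent, every object of $\MS_{X'}$ is a finite colimit of objects $j'_\sharp B$, where $j$ is the inclusion of an intersection of members of the cover. We have
$$\Ex_g(j'_\sharp B)\circ g_\sharp\Ex_j(B)=\Ex_{gj}(B),$$
and $\Ex_j$, $\Ex_{gj}$ are invertible. This proves 2.

Both sides of 3 commute with colimits in $M$ and with tensoring $M$ by invertible objects. So we may take $M=g_\sharp\one$ with $g$ smooth. The map is then the composite
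$$
f_*A\otimes g_\sharp\one\simeq g_\sharp g^*f_*A\simeq g_\sharp f'_*g'^*A\xrightarrow{\Ex_g}f_*g'_\sharp g'^*A\simeq f_*(A\otimes f^*g_\sharp\one),
$$
which is invertible by 2.
\end{proof}

To construct $f_!$ we need Nagata's theorem for derived schemes. We recall the argument (cf.\ \cite{GR}), since we impose no finiteness on the higher homotopy sheaves.

\begin{lemma}\label{nagata}
A separated morphism of finite type $X\to S$ factors as an open immersion followed by a proper morphism.
\end{lemma}

\begin{proof}
Choose an open immersion $j\colon X_\cl\to\bar X_0$ with $\bar X_0$ classical and proper over $S_\cl$ (\cite[Tag 0F41]{St}). After blowing up an ideal of finite type whose zero set is the boundary, we may assume that $j$ is affine. Endow the space $\bar X_0$ with the sheaf of derived rings
$$\OO_{\bar X_0}\times_{j_*\pi_0\OO_X}j_*\OO_X .$$
Its $\pi_0$ is $\OO_{\bar X_0}$, and its higher homotopy sheaves are the quasi-coherent sheaves $j_*\pi_i\OO_X$. It thus defines a derived scheme over $S$, with truncation $\bar X_0$, that contains $X$ as an open subscheme.
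\end{proof}

\begin{lemma}\label{purity}
In the situation of \ref{gysin}, the composite
$$\theta_s\colon p_\sharp s_*\xrightarrow{\gys_s}\Sigma^Ns^*s_*\to\Sigma^N$$
is invertible.
\end{lemma}

\begin{proof}
Suppose first that $V=\PP^n_S$. By (G1), $s^*\tau_p=\gys_s$. So $\theta_s$ is the composite of $\nu_ps_*$ with $p_*\Sigma^{\Omega_p}s_*\simeq\Sigma^N$, and it is invertible by (G4).

Now let $u\colon V'\to V$ be as in (G2). Then $u^*s_*\simeq s'_*$. The counit $u_\sharp u^*s_*\to s_*$ is invertible by Nisnevich excision, because the objects $s_*B$ are supported on $s$. By (G2), $\theta_s$ is invertible if and only if $\theta_{s'}$ is.

The assertion is local on $S$. Locally on $S$, some open neighbourhood of $s$ has an \'etale morphism to $\PP^n_S$ for which the preimage of the origin is $s$. Applying the previous paragraph twice reduces us to the first case.
\end{proof}

\begin{theorem}\label{six}
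The functor $S\mapsto\MS_S$ extends to a six-functor formalism in the sense of \cite{HM}, with an adjunction $(f_!,f^!)$ for every separated morphism of finite type $f$. In particular, $f_!$ is compatible with composition and with arbitrary base change, and it satisfies the projection formula. Moreover:
\begin{enumerate}
\item $f_!\simeq f_*$ if $f$ is proper, and $f_!\simeq f_\sharp$ if $f$ is an open immersion.
\item {\bf Poincar\'e duality:} if $f$ is smooth, then $f_!\Sigma^{\Omega_f}\simeq f_\sharp$ and $f^!\simeq\Sigma^{\Omega_f}f^*$.
\end{enumerate}
\end{theorem}

\begin{proof}
We apply the construction theorem of Liu and Zheng, in the form \cite[Proposition 3.3.3]{HM}. Its geometric hypotheses are the following. Open immersions, proper morphisms and separated morphisms of finite type must be stable under composition, base change and diagonals. Proper open immersions must be truncated. The factorization of Lemma \ref{nagata} must exist. All of these hold.

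Its other hypotheses are that $j_\sharp$, for open immersions $j$, and $f_*$, for proper $f$, satisfy base change and the projection formula, and that they commute with each other in cartesian squares. For $j_\sharp$ this is part of the smooth functoriality of $\MS$, and the rest is Theorem \ref{main}. We obtain coherent functors $f_!$ satisfying 1. They preserve colimits, because $j_\sharp$ and $f_*$ do, so they have right adjoints $f^!$.

Duality now follows by the argument of \cite[\S2.4]{CD}. Factoring $f$ as in Lemma \ref{nagata}, Theorem \ref{main} gives $g_\sharp f'_!\simeq f_!g'_\sharp$ in every square (\ref{square}) with $g$ smooth and $f$ separated of finite type. Take $g=f$ smooth, with projections $p_1,p_2$ and diagonal $\delta$. By Lemma \ref{purity},
$$
f_\sharp\simeq f_\sharp p_{2!}\delta_!\simeq f_!p_{1\sharp}\delta_*\simeq f_!\Sigma^{\Omega_f}.
$$
The formula for $f^!$ follows by passing to right adjoints.
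\end{proof}

\begin{remark}
Theorem \ref{main} contains its counterpart for $\SH$. Indeed, the $\Aff^1$-acyclic objects form the localizing ideal generated by the fibre of $\Aff^1_+\to\one$. For proper $f$, the functor $f_*$ preserves them by the projection formula. It also preserves $\Aff^1$-invariant objects, so it commutes with $\Aff^1$-localization.
\end{remark}

\section{Duality and Riemann-Roch theorems}

The first corollary settles the question of \cite[Remark 1.3]{AHI2}, where dualizability was obtained over fields of characteristic zero by means of weak factorization.

\begin{corollary}[Atiyah duality]\label{atiyah}
Let $f\colon X\to S$ be smooth and proper. Then $f_\sharp\Sigma^{-\Omega_f}\simeq f_*$. For every invertible $\xi\in\MS_X$, the object $f_\sharp\xi$ is dualizable, with dual $f_\sharp\Sigma^{-\Omega_f}\xi^{-1}$.
\end{corollary}

\begin{proof}
By Theorem \ref{six}, both functors are isomorphic to $f_!$. The projection formula shows that the canonical map
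$$
\one^{f_\sharp\xi}\otimes M=f_*\xi^{-1}\otimes M\longrightarrow f_*(\xi^{-1}\otimes f^*M)=M^{f_\sharp\xi}
$$
is invertible for all $M$. So $f_\sharp\xi$ is dualizable, with dual $f_*\xi^{-1}$.
\end{proof}

\subsubsection*{Closed immersions and blow-ups}

\begin{corollary}\label{modules}
For every closed immersion $i\colon Z\to S$, the functor $i_*$ induces an equivalence between $\MS_Z$ and the category of $i_*\one$-modules in $\MS_S$.
\end{corollary}

\begin{proof}
The functor $i_*$ is conservative, since smooth $Z$-schemes lift Zariski locally to smooth $S$-schemes. It preserves colimits and satisfies the projection formula. These three conditions imply the assertion, by \cite[Proposition 5.29]{MNN}.
\end{proof}

\begin{corollary}\label{blowup}
Let $i\colon Z\to X$ be a quasi-smooth closed immersion. Let $b$ be its derived blow-up (\cite{KR}), and let $h$ be the morphism from the exceptional divisor to $X$. For every $A\in\MS_X$, the following square is cartesian:
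$$
\xymatrix{A\ar[r]\ar[d]&b_*b^*A\ar[d]\\ i_*i^*A\ar[r]&h_*h^*A.}
$$
\end{corollary}

\begin{proof}
By the projection formula we may take $A=\one$. Locally on $X$, the morphisms $i$, $b$, $h$ are base changes of those attached to the origin of $\Aff^n_{\mathbb{Z}}$. By proper base change, it suffices to treat that case. There, evaluating the square on a smooth $\Aff^n$-scheme gives an instance of smooth blow-up excision for the unit of $\MS_{\mathbb{Z}}$.
\end{proof}

\subsubsection*{Riemann-Roch for oriented motivic spectra}

With duality at hand, the method of \cite{NN} applies without homotopy invariance.

\begin{para}[Borel-Moore homology]
Let $\EE$ be a homotopy commutative ring spectrum in $\MS_S$. For $a\colon X\to S$ separated of finite type, put
$$
\EE(X)=\bigoplus_{m,n}\bigl[\one,T^{\otimes m}\otimes a^*\EE[n]\bigr],\qquad
\EE^\BM(X)=\bigoplus_{m,n}\bigl[\one,T^{\otimes m}\otimes a^!\EE[n]\bigr].
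$$
If $f\colon Y\to X$ is proper, the counit $f_*f^!\to\id$ defines a functorial map $f_*\colon\EE^\BM(Y)\to\EE^\BM(X)$.

Assume that $\EE$ is oriented and that $X$ is smooth, of relative dimension $d$ on a given open and closed piece. The Thom class $t_\EE\colon\Sigma^{\Omega_a}\one\to T^{\otimes d}\otimes a^*\EE$ induces an isomorphism $\Sigma^{\Omega_a}a^*\EE\simeq T^{\otimes d}\otimes a^*\EE$ (\cite[\S6]{AHI1}). Together with Theorem \ref{six}, it gives an isomorphism
$$D_\EE\colon\EE^\BM(X)\to\EE(X).$$
For a proper morphism $f\colon Y\to X$ between smooth separated $S$-schemes, we define the \emph{direct image} $f_*\colon\EE(Y)\to\EE(X)$ as $D_\EE f_*D_\EE^{-1}$. It is compatible with composition.

Let $\varphi\colon\EE\to\FF$ be a ring morphism between oriented spectra, not necessarily preserving the orientations. Both $t_\FF$ and $\varphi(t_\EE)$ induce Thom isomorphisms for $\FF$. Hence there is a unique unit $\Td_\varphi(X)\in\FF(X)$ such that $t_\FF=\Td_\varphi(X)\cdot\varphi(t_\EE)$.
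\end{para}

\begin{corollary}\label{RR}
Let $S$ be any scheme, and let $f\colon Y\to X$ be a proper morphism between smooth separated $S$-schemes. For every $y\in\EE(Y)$,
$$
\Td_\varphi(X)\cdot\varphi(f_*y)=f_*\bigl(\Td_\varphi(Y)\cdot\varphi(y)\bigr).
$$
\end{corollary}

\begin{proof}
By the definition of the Todd class, $D_\FF\circ\varphi=\Td_\varphi\cdot(\varphi\circ D_\EE)$ on $X$ and on $Y$. In Borel-Moore homology, $\varphi$ commutes with $f_*$ by the naturality of the counit.
\end{proof}

\end{document}
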